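\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\LL}{\mathcal L}
\newcommand{\BB}{\mathcal B}
\newcommand{\NN}{\mathcal N}
\newcommand{\tp}{\mathsf T}
\newcommand{\dd}{\mathsf d}
\newcommand{\id}{\operatorname{id}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ccap}{\operatorname{Cap}}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}

\begin{document}
\title[Toral eigenfunctions on curved hypersurfaces]{A lower bound for toral eigenfunctions on curved hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

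\begin{abstract}
Bourgain and Rudnick showed that a real-analytic hypersurface of the flat torus with nonzero Gauss--Kronecker curvature lies in no nodal set of high frequency. They conjectured a uniform lower bound for the $L^2$-norm of the restriction, and proved it in dimensions two and three. We prove this bound up to a power of $\log\lambda$ in all higher dimensions, for every such hypersurface and every eigenfunction of large frequency $\lambda$. For smooth hypersurfaces the loss is $\lambda^\epsilon$.

The proof uses commutators of grazing reflections to carry a Gaussian beam around a short loop, from which it returns with a different phase.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

This paper is about how small an eigenfunction of the Laplacian on $\TT^d=\R^d/\Z^d$ can be along a fixed curved hypersurface $\Sigma$. An eigenfunction of frequency $\lambda$ is a nonzero sum
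\[
\varphi(x)=\sum_{\xi\in\Z^d,\ |\xi|=\lambda}a_\xi e^{2\pi i\xi\cdot x}.
\]
Suppose that $\Sigma$ is real analytic with nowhere vanishing Gauss--Kronecker curvature. The main theorem of Bourgain and Rudnick \cite{BR11} says that $\varphi$ does not vanish identically on $\Sigma$ once $\lambda$ is large. In \cite[Conjecture 1.9]{BR12} they proposed the quantitative form
\begin{equation}\label{conj}
\|\varphi\|_{L^2(\Sigma)}\geq c_\Sigma\|\varphi\|_2,\qquad\lambda\geq\lambda_\Sigma .
\end{equation}

\subsection{What is known}
For $d=2,3$ the bound \eqref{conj} is proved in \cite{BR09,BR12}, together with the matching upper bound. The upper bound has since been obtained by Demeter \cite{De} for the paraboloid in $\TT^4$, and by Gao, Zhang and Zhang \cite[Theorem 1.1]{GZZ} in every dimension: on a smooth compact patch with nowhere vanishing Gauss--Kronecker curvature,
\begin{equation}\label{upper}
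\|\varphi\|_{L^2(\Sigma)}\leq C_\Sigma\|\varphi\|_2 .
\end{equation}

Much less is known about the lower bound for $d\geq4$, which is listed as open in \cite[\S2.2]{BGSZ}. For closed $\Sigma$ it holds along a density one subsequence of any orthonormal eigenbasis, by Hezari and Rivi\`ere \cite{HR}. For arbitrary eigenfunctions, the only bound we know of is exponentially small in $\lambda$ and comes from the complex-analytic argument of \cite{BR11}; see \cite[\S10]{BR12}.

\subsection{Higher dimensions}
Our result is the following.

\begin{theorem}\label{main}
Let $d\geq4$ and let $\Sigma\subset\TT^d$ be a smooth hypersurface with nowhere vanishing Gauss--Kronecker curvature.

a) If $\Sigma$ is real analytic, there are $A=A_\Sigma$ and $\lambda_\Sigma$ such that every eigenfunction of frequency $\lambda\geq\lambda_\Sigma$ satisfies
\[
\|\varphi\|_{L^2(\Sigma)}\geq(\log\lambda)^{-A}\|\varphi\|_2 .
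\]

b) In general, for each $\epsilon>0$, every eigenfunction of frequency $\lambda\geq\lambda_{\Sigma,\epsilon}$ satisfies $\|\varphi\|_{L^2(\Sigma)}\geq\lambda^{-\epsilon}\|\varphi\|_2$.
\end{theorem}

The hypersurface may be an arbitrarily small patch, with principal curvatures of any signs. We do not remove the logarithm, so \eqref{conj} itself remains open for $d\geq4$.

Every point of the torus is within $O(1/\lambda)$ of the nodal set of a real eigenfunction. The next statement, which is the only one that uses \eqref{upper}, is therefore sharp up to the logarithm.

\begin{corollary}\label{cor}
Under the hypotheses of Theorem~\ref{main}(a), there is $A'$ such that for large $\lambda$ some point of $\Sigma$ is at distance at least $\lambda^{-1}(\log\lambda)^{-A'}$ from the nodal set of $\varphi$.
\end{corollary}

\subsection{About the proofs}
Put $h=1/(2\pi\lambda)$. We pair $\varphi$ with Gaussian beams along oriented lines of $\R^d$. The pairing is invariant under lattice translations. If $\varphi$ is small on $\Sigma$, it is also nearly invariant under reflection in $\Sigma$ (\S\ref{sec:beams}). We look for a short word in these operations that moves a ball of lines by a distance of about $h$. Such a word only multiplies the beams by a nonconstant phase, so $\varphi$ has little mass on part of that ball. In \S\ref{sec:proof} this smallness is spread to all frequencies.

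The main work is to find the word. Reflections between distant copies of $\Sigma$ are typically strongly expanding, and a grazing reflection is a strong shear. In \S\ref{sec:geom} we construct, for $d\geq4$, two conjugates of grazing reflections that almost commute. After a rescaling both are close to the identity, and their iterated commutators reach size $h$ at a length which is a power of $\log\lambda$ (\S\ref{sec:comm}).

Several ideas are borrowed. Spreading smallness between caps by reflections comes from \cite{BR11}. The role of the reflection map in restriction problems is familiar from Toth and Zelditch \cite{TZ}, and Gaussian beams are classical \cite{Ra}. Iterating commutators near the identity goes back to Zassenhaus and underlies the Solovay--Kitaev theorem \cite{Ki}; we use Ghys' version for analytic maps \cite{Gh}, and related commutator recursions appear in \cite{ET}.

We rely on Melrose's normal form, recalled in \S\ref{sec:geom}, and on two inequalities valid for all eigenfunctions $\psi$ of frequency $\lambda\geq1$. The first, due to Connes \cite{Co}, holds for any fixed ball $Q$. The second is due to Bourgain and Demeter \cite{BD}:
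\begin{equation}\label{cited}
\|\psi\|_2\ll_Q\|\psi\|_{L^2(Q)},\qquad
\|\psi\|_{2(d+1)/(d-1)}\ll_\delta\lambda^\delta\|\psi\|_2\quad(\delta>0).
\end{equation}
As usual $X\ll Y$ means $X\leq CY$.

\section{Some geometric constructions}\label{sec:geom}

\subsection{Lines, words and edges}
Put $n=d-1\geq3$. After shrinking $\Sigma$ and lifting it to $\R^d$, we may assume that in some orthonormal affine coordinates it is a graph $X(u)=(u,f(u))$, $|u|<r_0$, with $f(0)=0$ and $\nabla f(0)=0$, and that the Gauss map $N$ is a diffeomorphism onto its image. Write $\tau_Nv=v-2(v\cdot N)N$.

The oriented lines form the symplectic manifold
\[
\LL=\{(y,v):v\in S^n,\ y\in v^\perp\}\subset\R^{2d},
\]
with form $d(v\cdot dy)$ and volume $dy\,dv$. We write $H_p$ for the Hamilton field of $p$, and $\{p,q\}=H_pq$.

If a line of direction $v$ crosses $\Sigma$ transversally at $x$, its reflection is the line through $x$ of direction $\tau_{N(x)}v$. Following the crossing point continuously gives a local symplectic diffeomorphism $R$ of $\LL$, a \emph{branch} of the reflection. A \emph{letter} is a branch or a translation $\mathsf t_m$, $m\in\Z^d$. A \emph{word} is a composition of letters. The local inverse of a word is a word.

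\begin{lemma}\label{melrose}
Let the line $z_0$ be tangent to $\Sigma$ in a non-asymptotic direction. There is a smooth function $p$ near $z_0$, with $p(z_0)=0$ and $dp\neq0$, such that near the point of contact a line touches $\Sigma$ if $p=0$, misses it if $p<0$, and crosses it twice if $p>0$. The two branches on $\{p>0\}$ are $R_\pm=\exp(\pm\sqrt p\,H_p)$.
\end{lemma}

\begin{proof}
Melrose's theorem \cite{Me}, \cite[\S21.4]{Ho} concerns hypersurfaces $F=0$ and $G=0$ of a symplectic manifold, meeting transversally at a point where $\{F,G\}=0$, $\{F,\{F,G\}\}\neq0$ and $\{G,\{G,F\}\}\neq0$. It gives canonical coordinates in which they are $x_1=0$ and $\xi_1^2-x_1-\xi_d=0$.

It applies to $T^*_\Sigma\R^d$ and $\{|\xi|=1\}$, since the last double bracket is a nonzero multiple of the normal curvature. The characteristics of the second hypersurface are the lines. In the normal form they have canonical coordinates $x_2,\dots,x_{d-1},x_d+\xi_1$ and $\xi_2,\dots,\xi_d$. They meet $x_1=0$ where $\xi_1=\pm\sqrt{\xi_d}$, and reflection reverses $\xi_1$ there. Thus it shifts $x_d+\xi_1$ by $\mp2\sqrt{\xi_d}$, and we take $p=2^{2/3}\xi_d$.
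\end{proof}

An elementary defining function $p_*$ of the tangent lines is the critical value of $x_d-f(x_1,\dots,x_n)$ along the line, with its sign chosen so that $p/p_*>0$. By the Morse lemma, the crossing angles are $\asymp\sqrt{p_*}$, and $R_\pm(z)$ is a smooth function of $(z,\sqrt{p_*(z)})$. This function and $p_*$ are analytic if $\Sigma$ is.

An \emph{edge} at a line $z=(y,v)$ is a germ $q=p\circ w$, where $p$ is as in Lemma~\ref{melrose} and $w$ is a word with $w(z)=z_0$. On $\{q>0\}$ the maps
\begin{equation}\label{edgeword}
\exp(\pm\sqrt q\,H_q)=w^{-1}R_\pm w
\end{equation}
are words. The \emph{shadow} of $q$ is the function $\rho=q(\cdot,v)$ on $v^\perp$. We call the edge \emph{regular} if $\nabla\rho(y)\neq0$ and the Hessian $\rho''(y)$ is nondegenerate on $\nabla\rho(y)^\perp$. Its \emph{normals} are then $\pm\nabla\rho(y)/|\nabla\rho(y)|$.

The edge $p$ itself is regular, and its normal is that of $\Sigma$. Indeed, write $\Sigma$ as a graph over the tangent plane at the point of contact. The shadow vanishes where $y_d=\operatorname{crit}_tf(y'+tv)$, and the Hessian of the right side has determinant $\det f''/f''(v,v)\neq0$.

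\subsection{Turning the normal of a shadow}
Call $v,v'\in S^n$ \emph{adjacent} if $v=\tau_{N(x)}v'\neq v'$ for some $x\in\Sigma$. By the curvature hypothesis, $x\mapsto\tau_{N(x)}v'$ is a local diffeomorphism $\Sigma\to S^n$ wherever $N(x)\cdot v'\neq0$.

\begin{lemma}\label{chain}
Any two directions are joined by a chain of adjacent directions. The chains can be taken of bounded length, with reflection points in a fixed compact subset of $\Sigma$ and angles bounded below.
\end{lemma}

\begin{proof}
Adjacency is symmetric and open, and every direction has a neighbour. Since $S^n$ is connected, chains exist. The pairs joined in at most $j$ steps, with $|u|<r_0-1/j$ and angles greater than $1/j$, form an increasing open cover of the compact set $S^n\times S^n$.
\end{proof}

\begin{lemma}\label{normals}
For every $v\in S^n$, the normals of regular edges at lines of direction $v$ are dense in the unit sphere of $v^\perp$.
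\end{lemma}

\begin{proof}
Let $\NN_v$ be the closure of this set of normals. Suppose that $v,v'$ are adjacent at $x$. Let $(y',v')$ be the line through $x$, let $R$ be the branch at $x$, and let $M:v'^\perp\to v^\perp$ be the differential at $y'$ of the direction of $R(\cdot,v')$. It is invertible. We claim that
\begin{equation}\label{step}
\nu\in\NN_v\quad\Longrightarrow\quad M^\tp\nu/|M^\tp\nu|\in\NN_{v'} .
\end{equation}
Let $q$ be a regular edge at $(y,v)$ with shadow $\rho$. By Dirichlet's theorem there are $T\to\infty$ and $m\in\Z^d$ with $m-Tv\to0$. For bounded $\zeta\in v'^\perp$, the line $R(y'+\zeta/T,v')$ passes through $x+O(1/T)$ in the direction $v+M\zeta/T+O(T^{-2})$. Hence
\[
q\circ\mathsf t_{-m}\circ R\,(y'+\zeta/T,v')\longrightarrow\rho(x^\perp+M\zeta)
\]
in $C^\infty$ near the solution of $x^\perp+M\zeta=y$, where $x^\perp$ is the projection of $x$ to $v^\perp$. For large $T$ the left side has a zero near this solution, at which it defines a regular edge. This proves \eqref{step}.

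By \eqref{step} and Lemma~\ref{chain} it suffices to treat $v=e$, the normal to $\Sigma$ at the origin. For a unit vector $u\in e^\perp$, let $O_\phi$ be the rotation by $\phi$ in the oriented plane $(u,e)$. Take a large odd $k$ and put $\phi_0=\pi/(4k)$. Let
\[
v_j=O_{(-1)^{j-1}2j\phi_0}u,\qquad N(x_j)=O_{(-1)^{j-1}\phi_0}e .
\]
Then $v_0=u$, $v_k=e$, and $v_{j-1},v_j$ are adjacent at $x_j$. Let $M_j:v_j^\perp\to v_{j-1}^\perp$ be the corresponding maps, and put
\[
\Phi(u)=M_k^\tp\cdots M_1^\tp e\in e^\perp\setminus\{0\}.
\]
If $u$ is not asymptotic, then $e\in\NN_u$, so $\Phi(u)/|\Phi(u)|\in\NN_e$. By continuity this holds for all $u$. It remains to show that $\Phi/|\Phi|$ is onto.

Identify $v_j^\perp$ and $T_{x_j}\Sigma$ with $e^\perp$ by the rotations $O_\phi$ that carry $e$ to $v_j$ and to $N(x_j)$. Then $e\in v_0^\perp$ becomes $-u$. The map $M_j$ is the composition of the projection along $v_j$ to $T_{x_j}\Sigma$, the differential of the Gauss map at $x_j$, and the differential of $N\mapsto\tau_Nv_j$. By rotational symmetry, the first and third have the form $cI+c'uu^\tp$ with $c,c'$ independent of $u$. For large $k$ the second is uniformly close to the differential of the Gauss map at the origin, and can be deformed linearly to it through invertible maps. Thus $\Phi$ is homotopic in $e^\perp\setminus\{0\}$ to an odd map. By Borsuk's theorem $\Phi/|\Phi|$ has odd degree, and so is onto.
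\end{proof}

\subsection{Two edges that almost commute}

\begin{proposition}\label{cusp}
There are edges $p_1,p_2$ at a common line $z_*$ such that, with $\eta=\{p_1,p_2\}$,
\[
\eta=\{p_1,\eta\}=\{p_2,\eta\}=0\quad\text{at }z_*,
\]
and $dp_1,dp_2,d\eta$ are linearly independent at $z_*$.
\end{proposition}

\begin{proof}
\emph{Step 1: three shadows.} The non-asymptotic tangent directions of $\Sigma$ form a nonempty open subset of $S^n$. Choose one, $v$, whose coordinates in a basis of $\Z^d$ are rationally independent. Let $S\subset v^\perp$ be the zero set of the shadow of the corresponding function $p$. Its Gauss map is open.

By Lemma~\ref{normals} there is a regular edge $q_0$, at a line $(y_0,v)$, whose normal $N_0$ is as close as we like to a non-asymptotic tangent vector of $S$. Since $n\geq3$, we can choose nearby points $y_1,y_2\in S$ whose normals $N_1,N_2$ are distinct, close to each other and orthogonal to $N_0$, and at which $N_0$ is non-asymptotic. Let $q_1,q_2$ be the germs of $p$ at $(y_1,v),(y_2,v)$, and put $\rho_i(y)=q_i(y_i+y,v)$.

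\emph{Step 2: bringing them together.} Let $T$ be large. Describe a line by its intersection $y$ with $v^\perp$ and by the projection $\xi/T$ of its direction to $v^\perp$. The symplectic form is $T^{-1}d\xi\wedge dy$. For the rest of the proof we take brackets with respect to $d\xi\wedge dy$, which does not affect the conclusion.

Put $\ell_0=0$, $\ell_1=1$, and let $\ell_2\neq1$ be close to $1$. The linear flow in direction $v$ on $\TT^d$ is minimal. So there are lattice points $m_i=t_iv-y_i+o(1)$ with $t_i=\ell_iT+o(T)$. Then
\begin{equation}\label{limit}
P_i:=q_i\circ\mathsf t_{-m_i}\longrightarrow\rho_i(y+\ell_i\xi)
\end{equation}
in $C^\infty$ on a fixed neighbourhood of the origin. Write $H_i=H_{P_i}$ and
\[
a=H_1P_0,\qquad b=H_0P_2 .
\]
For the limit functions, $\{P_i,P_j\}=(\ell_i-\ell_j)\nabla\rho_i\cdot\nabla\rho_j$ and $H_0^2P_j=\ell_j^2\rho_j''(\nabla\rho_0,\nabla\rho_0)$. Thus in the limit $a=b=0$ at the origin, while the values there of
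\[
\alpha=H_0^2P_1,\qquad\beta=H_0^2P_2,\qquad\gamma=H_1P_2
\]
are nonzero.

Moreover the limits of $P_0,P_1,P_2,a,b$ have independent differentials at the origin, once $\ell_2$ is close enough to $1$. It suffices to check this for $\ell_2=1$, in the variables $y$ and $y+\xi$. Then $P_1,P_2$ depend only on $y+\xi$, with gradients along $N_1,N_2$. The $y$-gradients of $P_0,a,b$ are along $N_0,\rho_0''N_1,\rho_0''N_2$, which are independent because $q_0$ is regular.

Hence, for all large $T$, these five functions and $2n-5$ fixed linear functions form uniformly smooth coordinates, whose range contains a fixed neighbourhood of $0$.

\emph{Step 3: a grazing reflection.} By \eqref{edgeword}, $F=\exp(sH_0)$ with $s=\pm T\sqrt{P_0}$ is a word on $\{P_0>0\}$. We take
\[
p_1=P_1,\qquad p_2=P_2\circ F=G(z,s(z)),\qquad G(z,s):=P_2(\exp(sH_0)z).
\]
Put $\delta=T^{-2}$. For $(t,A,B)$ in a compact set on which $t$ has a fixed sign, give $s$ that sign. Consider the point $z(t,A,B)$ with
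\[
P_0=\delta^3t^2,\qquad a=\delta tA,\qquad b=\delta tB,\qquad P_1=0,
\]
with the $2n-5$ linear coordinates zero, and with $P_2$ determined by $G(z,\delta t)=0$ through the implicit function theorem. At this point $s=\delta t$ and $p_1=p_2=0$. All limits below are as $T\to\infty$, and hold in $C^1$ with respect to $(t,A,B)$.

Differentiating $s^2=P_0/\delta$ gives
\[
H_1s=\frac A{2\delta},\qquad H_1^2s=\frac{H_1a}{2\delta s}-\frac{(H_1s)^2}s .
\]
Also $G_{ss}\to\beta$ and $G_s/s\to B+\beta$, since $G_s(z,0)=b$. Let $H_1G$ denote the derivative at fixed $s$. Then
\[
\eta=H_1G+G_sH_1s\longrightarrow\gamma+\tfrac12tA(B+\beta),
\]
and
\[
\delta^2H_1^2p_2=\delta^2(H_1s)^2\Big(G_{ss}-\frac{G_s}s\Big)+O(\delta)\longrightarrow-\tfrac14A^2B .
\]
Since $F$ is symplectic, $H_{p_2}^2p_1$ at $z$ equals $H_2^2(P_1\circ F^{-1})$ at $F(z)$. The last computation applies there, with $(P_1,P_2,s)$ replaced by $(P_2,P_1,-s)$. The quantities $A=H_1P_0/s$ and $B=H_0P_2/s$ are replaced by $b(Fz)/s\to B+\beta$ and $a(Fz)/s\to A-\alpha$. Hence
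\[
\delta^2H_{p_2}^2p_1\longrightarrow-\tfrac14(B+\beta)^2(A-\alpha).
\]

The three limits have a nondegenerate common zero at
\[
(t,A,B)=\big(-2\gamma/(\alpha\beta),\ \alpha,\ 0\big).
\]
It persists for large $T$. Fix such a $T$ and let $z_*$ be the resulting line. Modulo $dP_0$ we have $dp_2=dP_2+O(\delta)$, so $dp_1,dp_2$ are independent. Both annihilate $\partial z/\partial t$, whereas $\partial\eta/\partial t$ is close to $\alpha\beta/2\neq0$.
\end{proof}

\section{A short word with displacement $h$}\label{sec:comm}

To treat both parts of Theorem~\ref{main} together, put
\[
K=\log(1/h)\ \text{ in case (a)},\qquad K=h^{-\epsilon}\ \text{ in case (b)},
\]
where $\epsilon>0$ is fixed and sufficiently small in terms of $\Sigma$. We write $X\la Y$ if $X\leq K^CY$ for all sufficiently small $h$, with an exponent $C$ that depends on $\Sigma$ \emph{but not on $\epsilon$}. Thus $X\ga1$ means $X\geq K^{-C}$.

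\begin{proposition}\label{word}
For small $h$ there are a ball $\Omega\subset\LL$ of radius $\ga1$ and a word $W=g_L\cdots g_1$ on $\Omega$, of length $L\la1$, with the following properties.

i) Each partial product $g_l\cdots g_1$, $0\leq l\leq L$, is injective on $\Omega$, has derivative $\la1$, and takes values in a fixed compact set. All reflections occur in a fixed compact subset of $\Sigma$, at angles $\ga1$.

ii) $\|W-\id\|_{C^1(\Omega)}\la h$, and $|W(z)-z|\ga h$ for all $z\in\Omega$.
\end{proposition}

\subsection{Rescaling}
Complete $p_1,p_2,\eta$ from Proposition~\ref{cusp} to coordinates $(p_1,p_2,\eta,z')$ centred at $z_*$. For small $\sigma>0$ and $x\in\R^{2n}$ near $x_*=(1,1,1,0)$, let $\Psi_\sigma(x)$ be the line with
\[
p_1=\sigma^{10}x_1,\qquad p_2=\sigma^{10}x_2,\qquad\eta=\sigma^6x_3,\qquad z'=\sigma^3x'.
\]
Put $W_i=\Psi_\sigma^{-1}\circ\exp(\sqrt{p_i}H_{p_i})\circ\Psi_\sigma$ for $i=1,2$.

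The flow of $H_{p_1}$ runs for time $\sigma^5\sqrt{x_1}$ and stays within $O(\sigma^3)$ of $z_*$, where $H_{p_1}\eta=O(\sigma^3)$. So it preserves $p_1$, changes $z'$ by $O(\sigma^5)$ and $\eta$ by $O(\sigma^8)$, and changes $p_2$ by $\sigma^5\sqrt{x_1}\,(\sigma^6x_3+O(\sigma^8))$. The flow of $H_{p_2}$ behaves symmetrically. Therefore
\begin{equation}\label{near}
W_i(x)=x+\sigma X_i(x)+O(\sigma^2),\qquad X_1=x_3\sqrt{x_1}\,\partial_2,\quad X_2=-x_3\sqrt{x_2}\,\partial_1 .
\end{equation}
The map $\sigma^{10}W_i$ is smooth in $(x,\sigma)$ up to $\sigma=0$. By \eqref{near}, so is $W_i$.

In case (a) we can make $W_i$ analytic in $(x,\sigma)$ near $(x_*,0)$. Write $p_i=e_i\cdot(p_*\circ w_i)$, with $w_i$ a word and $e_i$ smooth and positive. In the definition of $\Psi_\sigma$ only, replace $e_i$ by its Taylor polynomial $\tilde e_i$ of degree $10$ in an analytic chart at $z_*$, modify $\eta$ accordingly, and take $z'$ analytic. The coordinates $x$ change by $O(\sigma^2)$, so \eqref{near} persists. Now $\sqrt{p_*\circ w_i}=\sigma^5\sqrt{x_i/\tilde e_i}$ is analytic in $(x,\sigma)$. By the remark after Lemma~\ref{melrose}, so is $\sigma^{10}W_i$, and hence so is $W_i$.

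\subsection{The commutators do not degenerate}
Define
\[
W_{j+2}=W_j^{-1}W_{j+1}^{-1}W_jW_{j+1}.
\]
Thus $W_j$ is a product of at most $4^j$ of the maps $W_1^{\pm1},W_2^{\pm1}$. Let $k_1=k_2=1$ and $k_{j+2}=k_j+k_{j+1}$.

\begin{lemma}\label{leading}
For each $j$ we have $W_j(x)=x+\sigma^{k_j}X_j(x)+O_j(\sigma^{k_j+1})$ in $C^1$ near $x_*$, where $|X_j(x_*)|\geq4^{-k_j}$.
\end{lemma}

\begin{proof}
For maps $g=\id+\phi$ and $g'=\id+\phi'$,
\begin{equation}\label{commid}
gg'-g'g=(\phi\circ g'-\phi)-(\phi'\circ g-\phi').
\end{equation}
This gives the expansion, with $X_{j+2}=\pm[X_j,X_{j+1}]$.

For $\kappa\in\R^2$ let $Y_\kappa$ be the Hamilton field of the monomial with exponent $\kappa$ in the $(x_1,x_2)$-plane. With $\mathbf1=(1,1)$,
\[
[Y_\kappa,Y_{\kappa'}]=\det(\kappa,\kappa')\,Y_{\kappa+\kappa'-\mathbf1}.
\]
Hence $X_j=c_jx_3^{k_j}Y_{\kappa_j}$, where $c_1=c_2=\frac23$, $\kappa_1=(\frac32,0)$, $\kappa_2=(0,\frac32)$, and the vectors $\pi_j=\kappa_j-\mathbf1$ obey the Fibonacci recursion. By induction $\det(\pi_j,\pi_{j+1})=\pm\frac34$ and $\det(\pi_j,\mathbf1)\in\frac32\Z$. Therefore
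\[
\det(\kappa_j,\kappa_{j+1})\in\tfrac34+\tfrac32\Z .
\]
It follows that $|c_{j+2}|\geq\frac34|c_jc_{j+1}|$, so $\frac34|c_j|\geq2^{-k_j}$. Finally $\kappa_j$ is a nonzero point of $\frac12\Z^2$, so $|Y_{\kappa_j}(x_*)|=|\kappa_j|\geq\frac12$.
\end{proof}

\subsection{Proof of Proposition~\ref{word}}
It suffices to find $j$ with $4^j\la1$, a small $\sigma\ga1$, and a ball of radius $\ga1$ near $x_*$, on which $W_j$ satisfies (ii) and all its partial products in $W_1^{\pm1},W_2^{\pm1}$ are $C^1$-close to the identity. Indeed, we then take $W=\Psi_\sigma W_j\Psi_\sigma^{-1}$. The map $\Psi_\sigma$ is a fixed chart composed with a diagonal matrix whose entries lie in $[\sigma^{10},1]$. By \eqref{edgeword}, each $\exp(\pm\sqrt{p_i}H_{p_i})$ consists of two fixed words and one reflection at angle $\asymp\sigma^5$, whose derivative is $O(\sigma^{-5})$.

\emph{Case (b).} Fix $j$ with $k_j\geq1/\epsilon$ and put $\sigma=h^{1/k_j}\geq1/K$. By Lemma~\ref{leading}, the ball of radius $1/K$ about $x_*$ has the required properties.

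\emph{Case (a).} Let $\|g\|_r$ be the supremum of $|g(x)-x|$ on the complex ball of radius $r$ about $x_*$. By Cauchy's estimate and \eqref{commid}, there are $c,C>0$ such that
\[
\|g\|_r,\|g'\|_r\leq ct\quad\Longrightarrow\quad\|g^{-1}g'^{-1}gg'\|_{r-t}\leq Ct^{-1}\|g\|_r\|g'\|_r
\]
for holomorphic $g,g'$, as in \cite{Gh}. Fix a small $r$, and put $\delta_j=2^j\|W_j\|_{(4+2^{-j})r}$. We get $\delta_{j+2}\leq C\delta_j\delta_{j+1}$ as long as $\delta_j,\delta_{j+1}$ are small. Hence there are $C_1$ and $\sigma_0$, with $C_1\sigma_0$ as small as we wish, such that all $W_j$ are holomorphic for $|x-x_*|\leq4r$ and complex $|\sigma|\leq\sigma_0$, with
\begin{equation}\label{ghys}
\|W_j\|_{4r}\leq(C_1|\sigma|)^{k_j}.
\end{equation}
By the recursion, a partial product of $W_j$ is a composition of maps $W_i^{\pm1}$ in which each index $i$ occurs at most six times. Summing \eqref{ghys}, it is uniformly close to the identity on the ball of radius $3r$. It is therefore $C^1$-close on the ball of radius $2r$.

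The function $\sigma^{-k_j}(W_j(x_*)-x_*)$ is holomorphic in $|\sigma|\leq\sigma_0$ and bounded there by $C_1^{k_j}$. At $\sigma=0$ it has modulus at least $4^{-k_j}$. Apply the two-constants theorem in the disc slit along $[\sigma_0/4,\sigma_0/2]$. It gives a point of the slit at which $|W_j(x_*)-x_*|\geq C_2^{-k_j}$, with $C_2>1$ independent of $j$.

Take the largest $j$ with $C_2^{-k_j}\geq h$. Then $k_j\asymp K$, so $4^j\la1$. Let $Q$ be the closed real ball of radius $r$ about $x_*$. By continuity there is $\sigma\in(0,\sigma_0/2]$ with
\[
\max_Q|W_j-\id|=h,
\]
and \eqref{ghys} gives $\sigma\geq h^{1/k_j}/C_1\gg1$. By \eqref{ghys} again, a Taylor polynomial of degree $O(K)$ approximates $W_j-\id$ within $h$ in $C^1(Q)$. Markov's inequality for polynomials on a ball now gives $|DW_j-I|\ll K^2h$ on $Q$. In particular $|W_j-\id|\geq h/2$ on a ball of radius $\gg K^{-2}$ inside $Q$. \qed

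\section{Using Gaussian beams}\label{sec:beams}

Normalize $\|\varphi\|_2=1$ and index the frequencies by $\omega=\xi/\lambda\in S^n$:
\[
\varphi(x)=\sum_\omega a_\omega e^{i\omega\cdot x/h},\qquad\nu(U)=\sum_{\omega\in U}|a_\omega|^2 .
\]
Note that $\sum|a_\omega|\ll h^{-d/2}$. From now on all lines lie in a fixed compact subset of $\LL$.

\subsection{Beams}
A tangent vector to $\LL$ at the line through $x$ of direction $v$ is a pair of vectors in $v^\perp$: the transverse displacement at $x$ and the variation of direction. A \emph{beam} $b=(x,v,J,J')$ is a line with a base point $x$ and a frame of $n$ complex tangent vectors, written as maps $J,J':\C^n\to v^\perp\otimes\C$, such that
\begin{equation}\label{frame}
J^\tp J'=J'^\tp J,\qquad J'^*J-J^*J'=2iI .
\end{equation}
These conditions involve only symplectic products, so they are preserved by symplectic maps. They imply that $\|J'^{-1}\|\leq\|J\|$ and $\|J^{-1}\|\leq\|J'\|$, and that $\Gamma=JJ'^{-1}$ is symmetric with $\im\Gamma=(J'J'^*)^{-1}$. We call $b$ \emph{tame} if $|x|,\|J\|,\|J'\|\la1$.

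Extend $\Gamma$ to $\C^d$ by $\Gamma v=\frac1n(\operatorname{tr}\Gamma|_{v^\perp})v$, and define
\[
\BB(b)=h^{-n/4}(\det J')^{-1/2}\sum_\omega a_\omega\exp\frac ih\Big(\omega\cdot x+\tfrac12(\omega-v)\cdot\Gamma(\omega-v)\Big).
\]
The determinant is taken in an orthonormal basis of $v^\perp$, so $\BB(b)$ is defined up to a fourth root of unity. We compare such numbers by the distance $\dd(\alpha,\beta)=\min_{\zeta^4=1}|\alpha-\zeta\beta|$.

A \emph{standard} beam has $J'$ a real isometry and $J=iJ'$. It gives
\[
\BB_0(x,v)=h^{-n/4}\sum_\omega a_\omega e^{-|\omega-v|^2/2h}e^{i\omega\cdot x/h}.
\]

Lattice translations preserve $\BB$. Since $\omega\cdot v+\frac12|\omega-v|^2=1$, sliding the base point gives exactly
\begin{equation}\label{slide}
\BB(x+tv,v,J+tJ',J')=e^{it/h}\BB(x,v,J,J').
\end{equation}
A reflection at $x_0\in\Sigma$ acts on beams by $(x_0+tv,v)\mapsto(x_0+tv',v')$, where $v'=\tau_{N(x_0)}v$, and by its differential on the frame. All letters then commute with sliding and preserve the form $v\cdot dx$.

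\subsection{Two majorants}
Put $r_h=K^{C_0}h^{1/2}$. We take $C_0$ large compared with the exponents in Proposition~\ref{word}, which control all the beams and angles that we use. Since $K\geq\log(1/h)$, the Gaussians below are then $O(h^N)$ for every $N$ at distance more than $r_h$ from their centres.

Let $\varphi_v$ be the part of $\varphi$ with $|\omega-v|\leq r_h$. For a line $z=(y,v)$ set
\[
E(z)^2=h^{-n/2}\sum_{k\in\Z^d}(1+|k|)^{-2d}\int_0^1|\varphi_v(y+tv+hk/r_h)|^2dt .
\]
Say that a function $g$ on the cap $\Ccap(v,3r_h)$ has \emph{size} $M$ if its derivatives of each order $j\leq d$ are bounded by $Mr_h^{-j}$.

\begin{lemma}\label{majorant}
If $g$ has size $M$, and $x$ lies on $z$ with $|x|\la1$, then
\[
h^{-n/4}\Big|\sum_{|\omega-v|\leq r_h}a_\omega g(\omega)e^{i\omega\cdot x/h}\Big|\la ME(z).
\]
In particular $|\BB(b)|\la E(z)+h$ for every tame beam along $z$.
\end{lemma}

\begin{proof}
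Moving $x$ to $y+tv$, $0\leq t\leq1$, multiplies $g$ by a function of size $\la1$, as in \eqref{slide}. Extend $g$ homogeneously of degree zero, cut it off to the ball of radius $2r_h$ about $v$, and expand it as $\sum_kg_ke^{ik\cdot\omega/r_h}$. Then $\sum(1+|k|)^{2d}|g_k|^2\la M^2$. Apply Cauchy--Schwarz and average over $t$.
\end{proof}

Let $U^+$ denote the $r_h$-neighbourhood of $U\subset S^n$. Integrating first in $(y,t)$ and using Parseval's identity, we have
\begin{equation}\label{Emass}
\int_{v\in U}E^2\,dy\,dv\la\nu(U^+).
\end{equation}
Suppose that the fibres $\{y:(y,v)\in\mathcal A\}$ of a set $\mathcal A\subset\LL$ all have measure $\ll h^{1/8}$. H\"older's inequality and the second bound in \eqref{cited}, applied to $\varphi_v$, give
\begin{equation}\label{Ethin}
\int_{\mathcal A}E^2\,dy\,dv\la h^{c_d},\qquad c_d=\frac1{8(d+1)}.
\end{equation}

The second majorant lives on $\Sigma$. For a line of direction $v$ crossing $\Sigma$ at $X(u)$, put $\theta=DX(u)^\tp v$. Then $(u,\theta)$ are canonical coordinates. Each value is taken by just two lines, which are reflections of each other. Let $\psi=\varphi\circ X$, extended by zero, and
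\[
D(u,\theta)^2=h^{-3n/2}\sum_{k\in\Z^n}(1+|k|)^{-2d}\Big|\int_{|s|\leq r_h}\psi(u+s)e^{-i(\theta/h+k/r_h)\cdot s}ds\Big|^2 .
\]
Plancherel's theorem in $\theta$ gives
\begin{equation}\label{Dmass}
\iint D^2\,du\,d\theta\la\|\varphi\|_{L^2(\Sigma)}^2 .
\end{equation}

\subsection{An oscillatory integral}

\begin{lemma}\label{reflect}
Let $b_+$ be a tame beam whose line $z_+$ crosses a fixed compact subset of $\Sigma$ at an angle $\ga1$, with coordinates $(u,\theta)$. Let $b_-$ and $z_-$ be their reflections. Then $b_-$ is tame, and
\[
\dd(\BB(b_+),\BB(b_-))\la D(u,\theta)+h^{1/2}\big(E(z_+)+E(z_-)\big)+h .
\]
\end{lemma}

\begin{proof}
By \eqref{slide} we may take both base points to be $x=X(u)$. In the coordinates $(u,\theta)$ the two frames have the same components $(V,\Theta)$. These are matrices of norm $\la1$ and satisfy \eqref{frame}. Thus $M=-\Theta V^{-1}$ is symmetric, with $\|M\|\la1$ and $\im M=(VV^*)^{-1}\ga1$.

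Put $P=DX(u)$ and $M_\omega=M+\omega\cdot X''(u)$. The displacement $J_\pm$ is the projection of $PV$ to $v_\pm^\perp$. Differentiating $\theta=DX(u)^\tp v$ gives
\begin{equation}\label{law}
M_{v_\pm}V=-P^\tp J_\pm' .
\end{equation}
In particular $b_-$ is tame. Consider
\[
I=h^{-3n/4}(\det V)^{-1/2}\int_{|s|\leq r_h}\psi(u+s)\exp\frac ih\Big(-\theta\cdot s+\tfrac12s\cdot Ms\Big)ds .
\]
Expanding the Gaussian in a Fourier series, as in Lemma~\ref{majorant}, shows that $|I|\la D(u,\theta)$.

Now insert the series for $\varphi$. With $\kappa=P^\tp\omega-\theta$, the frequency $\omega$ contributes the phase
\[
\omega\cdot x+\kappa\cdot s+\tfrac12s\cdot M_\omega s+\omega\cdot X_3(s),\qquad X_3(s)=O(|s|^3).
\]
By Taylor's theorem, $e^{i\omega\cdot X_3(s)/h}=1+h^{1/2}\Pi+O(h^{2d})$ for $|s|\leq r_h$. Here $\Pi$ is a polynomial in $s/\sqrt h$, $\omega$ and $\sqrt h$, with bounded degree and coefficients. Dropping the remainder and extending the integral to $\R^n$ changes $I$ by $O(h)$. The resulting Gaussian integral is
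\begin{equation}\label{gauss}
(2\pi h)^{n/2}\det(-iM_\omega)^{-1/2}\,(1+h^{1/2}\tilde\Pi)\exp\frac ih\Big(\omega\cdot x-\tfrac12\kappa\cdot M_\omega^{-1}\kappa\Big),
\end{equation}
where $\tilde\Pi$ is a similar polynomial in $\kappa/\sqrt h$, $\omega$, $\sqrt h$ and the entries of $M_\omega^{-1}$.

We have $\|M_\omega^{-1}\|\la1$ and $\im(-M_\omega^{-1})\ga1$. On the sphere $|\kappa|\ga\min_\pm|\omega-v_\pm|$, because of the angle condition. The exponents in these three bounds do not depend on $C_0$. So only the two disjoint caps $|\omega-v_\pm|\leq r_h$ contribute, up to $O(h)$.

On either cap, drop the sign and write the projection of $\omega$ to $v^\perp$ as $\omega^\perp=J'c$. Then $\kappa=P^\tp\omega^\perp+O(|\omega-v|^2)$, and by \eqref{law}
\[
-P^\tp\omega^\perp\cdot M_v^{-1}P^\tp\omega^\perp=\omega^\perp\cdot PVc=\omega^\perp\cdot\Gamma\omega^\perp .
\]
We may therefore replace, in \eqref{gauss}, $\tilde\Pi$ by $0$, $\det M_\omega$ by $\det M_v$, and $-\kappa\cdot M_\omega^{-1}\kappa$ by $(\omega-v)\cdot\Gamma(\omega-v)$. The error is $h^{n/2}e^{i\omega\cdot x/h}$ times a function of size $\la h^{1/2}$, to which Lemma~\ref{majorant} applies.

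Finally, \eqref{law} shows that $\det M_v\det V$ equals $\iota\det J'$ up to sign. The factor $\iota=|\det(P,v_\pm)|\ll1$ is the same on both caps. Hence, for suitable determinations of $\BB(b_\pm)$,
\[
I=(2\pi i)^{n/2}\iota^{-1/2}\big(\BB(b_+)+\BB(b_-)\big)
\]
up to an error $\la h^{1/2}(E(z_+)+E(z_-))+h$. The lemma follows.
\end{proof}

\subsection{Going around the loop}
Put
\[
\Delta=\|\varphi\|_{L^2(\Sigma)}^2+h^{c_d}.
\]

\begin{proposition}\label{loop}
There are a ball $Q\subset\R^d$ and a cap $U\subset S^n$, both of radius $\ga1$, such that
\[
\int_U\int_Q|\BB_0(x,v)|^2dx\,dv\la\Delta .
\]
\end{proposition}

\begin{proof}
Take $W$ and $\Omega$ from Proposition~\ref{word}. Let $z=(y,v)\in\Omega$, and let $b$ be any beam along $z$ based at $y$, with $\|J\|,\|J'\|\leq2$. Apply the letters of $W$ in turn. Each increases the norm of the base point by $O(1)$, so by (i) all the resulting beams are tame. Lemma~\ref{reflect} gives
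\begin{equation}\label{sum}
\dd(\BB(Wb),\BB(b))\la\mathcal E(z):=\sum_lD_l(z)+h^{1/2}\sum_{l=0}^LE(g_l\cdots g_1z)+h .
\end{equation}
Here $D_l(z)$ is the value of $D$ at the $l$-th letter, when that letter is a reflection. The partial products are injective and preserve volume. So \eqref{Emass} and \eqref{Dmass} give $\int_\Omega\mathcal E^2\la\Delta$.

Write $W(z)=(y',v')$. The beam $Wb$ is based at $y'+tv'$ for a smooth function $t=t(z)$. Slide it back to $y'$. By (ii), all the data of the resulting beam are within $\la h$ of those of $b$. After extracting the factor $e^{iv\cdot(y'-y)/h}$, the weights in the two sums $\BB$ differ by a function of size $\la h^{1/2}$. Set
\[
S=t+v\cdot(y'-y).
\]
Then \eqref{slide}, Lemma~\ref{majorant} and \eqref{sum} give $\dd(e^{iS/h}\BB(b),\BB(b))\la\mathcal E(z)$, and so
\begin{equation}\label{phase}
\dist\big(S(z)/h,\tfrac\pi2\Z\big)\,|\BB(b)|\la\mathcal E(z).
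\end{equation}

Since the letters preserve $v\cdot dx$, we have $v'\cdot dy'+dt=v\cdot dy$. Therefore
\[
dS=(y'-y)\cdot dv-(v'-v)\cdot dy' .
\]
By (ii) we may replace $dy'$ by $dy$, and $W(z)-z$ by its projection to $T_z\LL$, with an error $\la h^2$. The symplectic form is nondegenerate, so $h\la|dS|\la h$ on $\Omega$.

Follow a gradient curve of $S$ from the centre of $\Omega$ for half the radius. Along it $S/h$ covers an interval of length $\ga1$, so at some point its distance from $\frac\pi2\Z$ is $\ga1$. By the upper bound on $dS$, this persists on a ball $\Omega'\subset\Omega$ of radius $\ga1$.

A standard beam based at $y+t_0v$, $|t_0|\leq1$, slides to a beam $b$ of the kind considered. Thus \eqref{phase} gives $|\BB_0(y+t_0v,v)|\la\mathcal E(y,v)$ on $\Omega'$. Square and integrate.
\end{proof}

\section{All frequencies: Proof of Theorem~\ref{main}}\label{sec:proof}

\subsection{The strategy}
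For each $v$, the function $\BB_0(\cdot,v)$ is an eigenfunction, of mass
\[
\mu(v)=\int_{\TT^d}|\BB_0(x,v)|^2dx=h^{-n/2}\sum_\omega|a_\omega|^2e^{-|\omega-v|^2/h}.
\]
In particular
\begin{equation}\label{numu}
\nu(U)\ll\int_{U^+}\mu .
\end{equation}
Call a set $U\subset S^n$ \emph{controlled} if $\int_U\mu\la\Delta$. We show that the cap of Proposition~\ref{loop} is controlled, and then reflect it over the sphere.

Let $(x_0,v_0)$ be one of the crossings supplied by Lemma~\ref{chain}. Let $Q$ be a ball about $x_0$ and $U$ a set of directions near $v_0$, both of sufficiently small diameter. Write $R(Q,U)$ for the set of reflections, by the branch at $x_0$, of the lines that meet $Q$ and have direction in $U$. Lemmas~\ref{majorant} and \ref{reflect} give $|\BB_0(x,v)|\la E(Rz)+D+h^{1/2}E(z)+h$, where $z$ is the line through $x$ of direction $v$. Hence
\begin{equation}\label{transfer}
\int_U\int_Q|\BB_0|^2\la\Delta+\int_{R(Q,U)}E^2 .
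\end{equation}

\subsection{Resonant directions}
Let $\mathcal R$ be the set of $v\in S^n$ such that $|k\cdot v|\leq h^{1/4}$ for some $k\in\Z^d$ with $0<|k|\leq h^{-1/(8d)}$. It has measure $\ll h^{1/8}$.

\begin{lemma}\label{resonant}
The set $\mathcal R$ is controlled.
\end{lemma}

\begin{proof}
Cover $S^n$ by finitely many fixed caps $U$, each with a fixed ball $Q$ for which \eqref{transfer} applies. By the curvature hypothesis, we may take them so small that the directions before and after reflection together form a coordinate system on the lines involved. The fibres of $R(Q,U\cap\mathcal R)$ then have measure $\ll h^{1/8}$. The first bound in \eqref{cited} gives $\mu(v)\ll\int_Q|\BB_0(x,v)|^2dx$. Integrate over $U\cap\mathcal R$, and apply \eqref{transfer} and \eqref{Ethin}.
\end{proof}

\begin{lemma}\label{spread}
If $Q$ is a ball of radius $\ga1$ and $\int_U\int_Q|\BB_0|^2\la\Delta$, then $U$ is controlled.
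\end{lemma}

\begin{proof}
By Lemma~\ref{resonant} it suffices to show that $\mu(v)\la\int_Q|\BB_0(x,v)|^2dx+h$ for $v\notin\mathcal R$. Let $0\leq\chi\leq1$ be a rescaled bump function supported in $Q$, with $\int\chi\ga1$. Expand $\int\chi|\BB_0|^2$ in the Fourier coefficients of $|\BB_0(\cdot,v)|^2$.

The frequency $k=0$ contributes $\mu(v)\int\chi$. The frequencies $|k|>h^{-1/(8d)}$ contribute $O(h)$, by the decay of $\widehat\chi$. Any other $k$ arises from pairs with $k=\lambda(\omega-\omega')$, and so $k\cdot(\omega+\omega')=0$. If both $\omega,\omega'$ were within $r_h$ of $v$, we would have $|k\cdot v|\leq|k|r_h\leq h^{1/4}$, contrary to $v\notin\mathcal R$. So these frequencies contribute $O(h)$ as well, by the decay of the Gaussian.
\end{proof}

\subsection{Conclusion}
By Proposition~\ref{loop} and Lemma~\ref{spread}, some cap of radius $\ga1$ is controlled.

Suppose that $\Ccap(v',r)$ is controlled, with $r\ga1$. Let $v$ be adjacent to $v'$ through one of the crossings of Lemma~\ref{chain}, at a point $x_0$. Take $U=\Ccap(v,cr)$, and let $Q$ be the ball of radius $cr$ about $x_0$. For a small fixed $c$, all lines of $R(Q,U)$ have direction in $\Ccap(v',r/2)$. By \eqref{Emass} and \eqref{numu},
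\[
\int_{R(Q,U)}E^2\la\int_{\Ccap(v',r)}\mu\la\Delta .
\]
Then \eqref{transfer} and Lemma~\ref{spread} show that $U$ is controlled.

The chains in Lemma~\ref{chain} have bounded length. So every direction is the centre of a controlled cap of radius $\ga1$, with uniform exponents. A number $\la1$ of these caps cover the sphere, and by \eqref{numu}
\[
1=\nu(S^n)\leq K^C\big(\|\varphi\|_{L^2(\Sigma)}^2+h^{c_d}\big).
\]
For small $h$ we have $K^Ch^{c_d}\leq\frac12$, so $\|\varphi\|_{L^2(\Sigma)}^2\geq\frac12K^{-C}$. With $K=\log(1/h)$ this is part (a). With $K=h^{-\epsilon}$ it is part (b), because $C$ does not depend on $\epsilon$. \qed

\subsection{Proof of Corollary~\ref{cor}}
We may assume that $\Sigma$ is a compact patch. Suppose that each of its points is within $\delta\leq1/(2\lambda)$ of a zero of $\varphi$. The interior gradient estimate at scale $1/\lambda$ gives
\[
|\varphi(x)|^2\ll\delta^2\lambda^{d+2}\int_{|y|<1/\lambda}|\varphi(x+y)|^2dy,\qquad x\in\Sigma .
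\]
Integrate over $\Sigma$ and apply \eqref{upper} to each eigenfunction $\varphi(\cdot+y)$. We get $\|\varphi\|_{L^2(\Sigma)}\ll\delta\lambda\|\varphi\|_2$, and Theorem~\ref{main}(a) yields $\delta\lambda\gg(\log\lambda)^{-A}$. \qed

\end{document}
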